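\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Mean-field limit to Euler--Maxwell and Euler--Poisson systems\\ from the Ginzburg--Landau wave equation}
\author{Claude}
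\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a quantified mean-field limit for the Ginzburg--Landau wave equation in the plane with a diverging number $N$ of vortices of core size $\e$. The limit is the relativistic pressureless Euler--Maxwell system when $N$ is comparable to $|\log\e|$, and the pressureless Euler--Poisson system when $\log|\log\e|\ll N\ll|\log\e|$. Both results follow from one modulated energy estimate, whose main ingredient is a space-time commutator bound for the stress carried by the vortex cores.
\end{abstract}

\section{Introduction}

\subsection{The systems}

This paper concerns the motion of a large number of vortices under the Ginzburg--Landau wave equation
\begin{equation}\label{GL}
\frac1{c^2}\pa_t^2u-\Delta u+\frac1{\e^2}(|u|^2-1)u=0,\qquad u:[0,T]\times\R^2\to\mathbb C .
\end{equation}
Here $\e$ is the size of a vortex core. We write $N=N_\e$ for the total degree of $u$ and set
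\[
L:=|\log\e|,\qquad c:=\sqrt{L/N}.
\]
This choice of $c$ only fixes the unit of time. A vortex then has mass $\pi L/c^2=\pi N$, while the others exert on it a force of order $N$.

Neu \cite{Neu} found by formal asymptotics that the vortices of \eqref{GL} behave like point charges in planar electrodynamics. For a fixed number of well-prepared vortices, Newton's law with logarithmic interaction was derived by Jerrard \cite{J99} and Lin \cite{Lin}, up to the first collision. A single vortex moving at relativistic speed is covered by \cite{J11}. The limit $N\to\infty$ has been studied for the two other Ginzburg--Landau flows. After the very dilute results of \cite{JS15,KS14}, Serfaty \cite{S17} treated the heat flow for $1\ll N\lesssim L$ and the Gross--Pitaevskii equation for $L\ll N\ll1/\e$; see also \cite{DS}. For classical point charges, the pressureless Euler--Poisson system was derived by Duerinckx and Serfaty in the appendix of \cite{S20}. For the wave flow \eqref{GL} we know of no result in which the number of vortices diverges.

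The expected limit is the following. Consider the currents and the Jacobian
\[
j_0:=\im(\bar u\,\pa_tu),\qquad j:=\im(\bar u\nabla u),\qquad Ju:=\im(\pa_1\bar u\,\pa_2u)=\tfrac12\curl j .
\]
Suppose that $j_0/N\to b$, $j/N\to v$, $c\to c_*\in(0,\infty]$, and that the vortices near $(t,x)$ have a common velocity $w(t,x)$. Transport of the vorticity, conservation of the current and balance of momentum then lead formally to
\begin{equation}\label{EM}
\left\{
\begin{aligned}
&\pa_tv+\omega w^\perp=\nabla b,\qquad \omega=\curl v,\\
&c_*^{-2}\pa_tb=\dv v,\\
&(\pa_t+w\cdot\nabla)(\gamma_*w)=-2\,(v+c_*^{-2}bw)^\perp,\qquad \gamma_*=(1-|w|^2/c_*^2)^{-1/2}.
\end{aligned}
\right.
\end{equation}
If $c_*<\infty$, this is the {\it relativistic pressureless Euler--Maxwell system} with charge density $\omega$, electric field $-v^\perp$ and magnetic field $b/c_*^2$. If $c_*=\infty$, it reduces to the repulsive {\it pressureless Euler--Poisson system}
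\begin{equation}\label{EP}
\pa_t\omega+\dv(\omega w)=0,\qquad \pa_tw+w\cdot\nabla w=2\nabla\Delta^{-1}\omega ,
\end{equation}
with $v=\nabla^\perp\Delta^{-1}\omega$ and $b=\Delta^{-1}\dv(\omega w^\perp)$. Our aim is to prove both limits, with a rate, for as long as \eqref{EM} has a smooth solution.

\subsection{Methodology}

We start from the argument of Choi and Jeong \cite{CJ} for the relaxation limit of the pressureless Euler--Riesz system. They add a modulated kinetic energy to a modulated interaction energy, and they treat the limit as an approximate solution. The one dangerous term in the time derivative is a commutator, namely a stress tensor paired with the gradient of the limit velocity, and it is bounded by the modulated energy itself. This use of the stress tensor goes back to \cite{Bre,Due,S20}; see \cite{Ros} for a survey.

For the field $u$ we put $D_t=\pa_t-iNb$, $D=\nabla-iNv$, $\gamma=(1-|w|^2/c^2)^{-1/2}$, and define the {\it modulated energy}
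\begin{equation}\label{defE}
\cE(t):=\int_{\R^2}\fe\,dx,\qquad
\fe:=\frac{\gamma}{2c^2}|D_tu+w\cdot Du|^2+\frac\gamma2\Big(|Du|^2-\frac{|w\cdot Du|^2}{c^2}\Big)+\gamma\frac{(1-|u|^2)^2}{4\e^2}.
\end{equation}
The first term is the modulated kinetic energy, and the second contains the modulated interaction energy. Using the limit current as a gauge is an idea of \cite{S17}. The density $\fe$ is a modulated stress-energy tensor contracted with the limit velocity, as in Salvi's work \cite{Sal} on a semiclassical limit without vortex cores.

In our problem $\cE$ is not small, because the cores carry the energy $\pi NL$, which is at least of order $N^2$. Every term in $\cE'$ must therefore be bounded by the {\it excess}
\begin{equation}\label{defD}
\cD(t):=(\cE(t)-\pi NL)_++N\log L .
\end{equation}
Two terms require work.

\medskip
\noindent\textbf{Force term.} The acceleration acts on the energy current, whereas the Lorentz force acts on the vortex current. We apply the vortex ball construction on tilted spacelike planes and find that the difference of these two currents is almost causal. All its components are then controlled by the excess. This is a form of the product estimate of \cite{SS04}.

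\medskip
\noindent\textbf{Commutator term.} No bound by $\cD$ can hold at a fixed time. Indeed, an elliptic deformation of size $\lambda$ of the cores costs the energy $\lambda^2NL$ but produces the stress $\lambda NL$; compare \cite{KS10}. We show that the bound does hold after integration in time. To this end we test the momentum equation with the displacement from a local centre of energy, taken over the largest disc that holds $3/2$ times the energy of one vortex. By finite speed of propagation, the radius of this disc is Lipschitz in space and time. Test fields that are affine near the vortices are classical \cite{J99,Lin}, nearest-neighbour radii are used in \cite{S20}, and our radius resembles the distance to a measure of \cite{CCM}. The new feature is that the field is built from the solution, so that no vortex has to be tracked.

\medskip
\noindent\textbf{Notation.} We write $x^\perp=(-x_2,x_1)$, $\rho=|u|^2$, $W=W(u)=(1-\rho)^2/(4\e^2)$ and $\|F\|_{L^1_{ul}}=\sup_x\|F\|_{L^1(B(x,1))}$. For a disc $B$, the concentric disc $\lambda$ times as large is $\lambda B$. Constants $C$ do not depend on $\e$ or $N$.

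\subsection{Main result}

We assume that the limit fields are smooth on $[0,T]\times\R^2$ and that, for some $K\ge2$ and all $t$,
\begin{equation}\label{H}
\begin{gathered}
(1+|x|)\big(|v|+|b|+|\nabla_{t,x}(v,b,w)|\big)+|w|+|\nabla^2_{t,x}w|\le K,\\
\|\pa_tb\|_{L^2}\le K,\qquad \supp\omega\subset B(0,K),\qquad \int\omega\,dx=2\pi .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm}
Let $(v,b,w)$ be a solution of \eqref{EM} that satisfies \eqref{H} and $\sup|w|<c_*$. Let $N=N_\e$ be positive integers in one of the following regimes.
\begin{itemize}
\item[(i)] Euler--Poisson case: $c_*=\infty$ and $N/L\to0$. We set $\delta_\e=\sqrt{N/L}$.
\item[(ii)] Euler--Maxwell case: $c_*<\infty$ and $L/N\to c_*^2$. We set $\delta_\e=|c-c_*|$.
\end{itemize}
Let $u=u_\e$ be smooth solutions of \eqref{GL} with $\cE(0)\le\pi NL+N^2$. Then for all small $\e$,
\begin{equation}\label{main}
\begin{aligned}
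\sup_{0\le t\le T}\bigg(&\frac{|\cE(t)-\pi NL|}{N^2}+\frac{\|D_tu+w\cdot Du\|_{L^2}^2}{NL}
+\Big\|\frac jN-v\Big\|_{L^1_{ul}}^2+\frac1{c^2}\Big\|\frac{j_0}N-b\Big\|_{L^1_{ul}}^2\bigg)\\
&\le C\bigg(\frac{(\cE(0)-\pi NL)_+}{N^2}+\frac{\log L}{N}+\delta_\e^2\bigg).
\end{aligned}
\end{equation}
In particular, if $N/\log L\to\infty$ and $\cE(0)\le\pi NL+o(N^2)$, then, uniformly in $t\in[0,T]$,
\[
\frac jN\to v\quad\text{in }L^1_{ul}(\R^2),\qquad \frac2N\,Ju\to\omega\quad\text{in the sense of distributions}.
\]
In case (ii) we also have $j_0/N\to b$ in $L^1_{ul}(\R^2)$.
\end{theorem}

\subsection{Remarks}

\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item If $\omega(0)\ge0$, there are smooth data with $\cE(0)\le\pi NL+CN\log L$; see Lemma \ref{lem:data}. Smooth data give global smooth solutions of \eqref{GL}, by the standard theory of the defocusing cubic wave equation and finite speed of propagation. For such data the right side of \eqref{main} is $C(N^{-1}\log L+\delta_\e^2)$.

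\item The smoothness of the limit is a hypothesis. For \eqref{EP}, the usual short-time solution with $\omega(0),w(0)\in C_c^\infty$ satisfies \eqref{H}. There $\pa_tb=O(|x|^{-2})$ because $\int\omega w\,dx$ is conserved. For $c_*<\infty$, examples are the radial flows $b=0$, $v=r^{-1}\mu(t,r)e_\theta$, $w=w(t,r)e_r$. They are obtained by solving $(\pa_t+w\pa_r)\mu=0$ and $(\pa_t+w\pa_r)(\gamma_*w)=2\mu/r$ along characteristics. A local theory in three space dimensions is given in \cite{Sal}.

\item We assume nothing about the distances between vortices or about their individual degrees. Collisions, radiation and the creation of pairs are all allowed, since the proof shows that they involve only an amount $O(\cD)$ of energy.

\item The estimate \eqref{main} gives no convergence when $N\lesssim\log L$, because our lower bounds lose $O(\log L)$ per vortex. We also do not treat $N\gg L$, and we construct data only for vorticity of one sign.
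\end{enumerate}

Section \ref{sec:mod} contains the modulated energy estimates. In Section \ref{sec:proof} we deduce Theorem \ref{thm} and construct the initial data.

\section{Modulated energy estimates}\label{sec:mod}

In this section $1\le N\le KL$, and the fields $(v,b,w)$ satisfy \eqref{H}, the first line of \eqref{EM}, and $|w|\le(1-K^{-1})c$. The other two equations need only hold approximately. We set
\[
h_1:=c\dv v-c^{-1}\pa_tb,\qquad h_2:=(\pa_t+w\cdot\nabla)(\gamma w)+2(v+c^{-2}bw)^\perp ,
\]
and we assume that $\delta:=\sup_t(\|h_1\|_{L^2}+\|h_1\|_{L^\infty}+\|h_2\|_{L^\infty})\le1$. All constants depend only on $K$ and $T$, and $\e$ is small in terms of these.

We use the coordinate $x^0=ct$ and the metric $g=\mathrm{diag}(-1,1,1)$. Greek indices run over $0,1,2$, and $\epsilon$ is the permutation symbol with $\epsilon_{012}=\epsilon^{012}=1$. The norm of a tensor is the Euclidean norm of its components. Define
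\begin{gather*}
A_\mu=N(b/c,v),\qquad U^\mu=\gamma(1,w/c),\qquad D_\mu=\pa_\mu-iA_\mu,\qquad X=U^\mu D_\mu u,\\
S_{\mu\nu}=\re(\overline{D_\mu u}\,D_\nu u),\qquad \cT_{\mu\nu}=S_{\mu\nu}-g_{\mu\nu}\big(\tfrac12S^\alpha_\alpha+W\big).
\end{gather*}
The energy current, the vortex current and the {\it excess current} are
\[
P^\mu=-\cT^{\mu\nu}U_\nu,\qquad V^\mu=\tfrac12\epsilon^{\mu\alpha\beta}\im(\pa_\alpha\bar u\,\pa_\beta u),\qquad \cZ^\mu=P^\mu-LV^\mu .
\]
Then $P^0=\fe$ and $V^0=Ju$, and $\fe$ is comparable to $\sum_\mu|D_\mu u|^2+W$. Let $e=\frac12\sum_\mu|\pa_\mu u|^2+W$ be the unmodulated energy density, and put $e_*=e+\fe$. Note that $e_*\le C(\fe+|A|^2\rho)$ and $|\cZ|\le CLe_*$.

Let $a_\nu=U^\mu\pa_\mu U_\nu$ be the acceleration. The tensor $\pa_\mu U_\nu+U_\mu a_\nu$ lives on the plane orthogonal to $U$. We denote its trace by $\vartheta$ and its symmetric trace-free part by $\sigma_{\mu\nu}$. Finally, let
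\[
f_\kappa=\frac2L\epsilon_{\kappa\mu\nu}A^\mu U^\nu,\qquad Y^\mu=\tfrac12A^\alpha A_\alpha U^\mu-A^\alpha U_\alpha A^\mu .
\]
Both $a$ and $f$ are orthogonal to $U$, and the spatial part of $a-f$ is $\gamma c^{-2}h_2$. By \eqref{H} and $c\ge K^{-1/2}$,
\begin{equation}\label{coef}
\begin{gathered}
|\pa U|+|\sigma|+|\vartheta|+|f|+|\pa f|\le\frac{C}{c(1+|x|)},\qquad |\pa\sigma|\le\frac Cc,\qquad |a-f|\le\frac{C\delta}{c^2},\\
|A|\le\frac{CL}{1+|x|},\qquad |Y|+|\pa Y|\le\frac{CL^2}{(1+|x|)^2}.
\end{gathered}
\end{equation}

\begin{lemma}[Energy identity]\label{lem:id}
Every smooth solution of \eqref{GL} satisfies
\begin{equation}\label{id}
\pa_\mu P^\mu=-\sigma^{\mu\nu}S_{\mu\nu}-f_\mu\cZ^\mu-\tfrac12\vartheta(|X|^2-2W)-(a-f)_\mu P^\mu+\frac Nc h_1\im(\bar uX)+Y^\mu\pa_\mu\rho .
\end{equation}
If $\cE(0)<\infty$, then $\cE$ is absolutely continuous on $[0,T]$, and $\cE'$ is $c$ times the integral over $\R^2$ of the right side of \eqref{id}.
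\end{lemma}

\begin{proof}
Let $F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu$, so that $[D_\mu,D_\nu]=-iF_{\mu\nu}$. The first line of \eqref{EM} says that $F_{\mu\nu}U^\nu=0$. By \eqref{GL},
\[
D^\mu D_\mu u=\e^{-2}(\rho-1)u-2iA^\mu D_\mu u-i(\pa^\mu A_\mu)u+A^\alpha A_\alpha u ,
\]
and $\pa^\mu A_\mu=Nh_1/c$. It follows that
\[
\pa^\mu\cT_{\mu\nu}=-2A^\mu\im(\overline{D_\mu u}\,D_\nu u)-F_{\mu\nu}\im(\bar uD^\mu u)-\frac Nch_1\im(\bar uD_\nu u)+\tfrac12A^\alpha A_\alpha\pa_\nu\rho .
\]
Moreover $\im(\overline{D_\mu u}\,D_\nu u)=\epsilon_{\kappa\mu\nu}V^\kappa+\frac12(A_\mu\pa_\nu\rho-A_\nu\pa_\mu\rho)$. Contracting with $-U^\nu$, we get
\[
-U^\nu\pa^\mu\cT_{\mu\nu}=Lf_\kappa V^\kappa+\frac Nch_1\im(\bar uX)+Y^\mu\pa_\mu\rho .
\]
The trace of $\cT$ on the plane orthogonal to $U$ is $|X|^2-2W$. Hence
\[
-\cT^{\mu\nu}\pa_\mu U_\nu=-a_\mu P^\mu-\sigma^{\mu\nu}S_{\mu\nu}-\tfrac12\vartheta(|X|^2-2W).
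\]
The sum of the last two identities is \eqref{id}.

The right side of \eqref{id} is bounded by $C_\e(\fe+(1+|x|)^{-3}+h_1^2)$, and $|P|\le C\fe$. Integration over wide backward cones and Gr\"onwall's lemma show that $\cE$ is bounded on $[0,T]$. We may then integrate \eqref{id} against spatial cutoffs that tend to $1$.
\end{proof}

The rest of the section proves the following proposition.

\begin{proposition}\label{prop}
Let $u$ be a smooth solution of \eqref{GL} with $\cE\le L^3$ on $[0,T_*]$, where $T_*\le T$. Then for $t\in[0,T_*]$,
\begin{gather}
|\cE(t)-\pi NL|+\int\big(|X|^2+W+\min\{\fe,L^{10}\}\big)\,dx\le C\cD(t),\label{coer}\\
\cE(t)\le\cE(0)+C\int_0^t\cD(t')\,dt'+CN^2\delta^2+C .\label{growth}
\end{gather}
\end{proposition}

We work with the three lengths
\[
\ell_1=L^{-20},\qquad \ell_0=L^{-5},\qquad R=\exp(L^5).
\]
The hypothesis $\cE\le L^3$ gives $\|\rho-1\|_{L^2}\le2\e L^{3/2}$ and, with \eqref{coef},
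\begin{equation}\label{crude}
\sup_y\int_{B(y,1)}e_*\,dx+\int\frac{e_*}{1+|x|}\,dx\le CL^3,\qquad \int_{|x|\le2R^2}e_*\,dx\le CL^7 .
\end{equation}

\subsection{Vortex cores}

The first lemma is static. It says that all the energy, up to the local excess, lies in isolated cores of degree one. Its proof uses the ball construction of Jerrard \cite{J99b} and Sandier \cite{San}, see \cite[Chapter 4]{SS07}, and the Jacobian estimate of \cite{JSo}. We include the details.

\begin{lemma}[Localized lower bound]\label{lem:core}
Fix $K_1\ge1$. Let $\Omega$ be a disc of radius $2K_1\ell_0$, and let $\chi$ be supported in $\frac12\Omega$, with $0\le\chi\le1$ and $|\nabla\chi|\le K_1/\ell_0$. Let $\psi:\bar\Omega\to\mathbb C$ be smooth, let $|\mathsf A|\le K_1L$, and put $\fe_0=\frac12|\nabla\psi-i\mathsf A\psi|^2$. Let $\tilde\fe$ be a function such that
\[
\tilde\fe\ge\fe_0+W(\psi),\qquad E:=\int_\Omega(\tilde\fe+|\nabla\psi|^2)\le L^4 .
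\]
Then there is a finite, possibly empty, family of closed discs, called cores, whose union $\cC$ has area at most $\pi\ell_1^2$. For each core $B$, the disc $40B$ lies in $\Omega$ and has radius at most $\ell_1$, and
\begin{equation}\label{core}
\int_B\tilde\fe\ge\tfrac45\pi L,\qquad \int_{40B}\tilde\fe\le\tfrac75\pi L .
\end{equation}
Moreover, with $C$ depending only on $K_1$,
\begin{equation}\label{loc}
\frac1C\Big(\int\chi(\tilde\fe-\fe_0)+\int_{\Omega\setminus\cC}\chi\tilde\fe\Big)\le\int\chi(\tilde\fe-LJ\psi)+C\frac{\log L}L\int\chi\tilde\fe+CL^{-10}E .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\rho=|\psi|^2$, so that $\|1-\rho\|_{L^2}\le2\e\sqrt E$. For every disc $B\subset\Omega$ of radius at most $\ell_1$,
\begin{equation}\label{smallA}
\int_B|\mathsf A|^2\rho\le CL^2(\ell_1^2+\ell_1\e\sqrt E)\le CL^{-38}.
\end{equation}

\smallskip
\noindent{\it Step 1: growing discs.}
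Let $\zeta\in C_c^\infty(\Omega;[0,1])$ equal $1$ on $\frac34\Omega$, with $|\nabla\zeta|\le C/\ell_0$, and put $\varphi=\zeta(1-\rho)$. The set $\{\frac1{2L}\le|\varphi|\le\frac1L\}$ has area at most $16\e^2L^2E$, and $\zeta|\psi|\le2$ on it. The integral of $|\nabla\varphi|$ over this set is therefore at most $C\e LE$. By the coarea formula and Sard's theorem, some regular level set $\{|\varphi|=\lambda\}$ with $\frac1{2L}\le\lambda\le\frac1L$ has length at most $C\e L^6$.

Each component of this level set lies, together with the region it encloses, in a disc whose radius is its length. Two discs that meet can be merged into one disc whose radius is the sum of theirs. After enlarging and merging, we obtain a finite family $\cB(0)$ of disjoint closed discs of total radius $\e L^7$, outside of which $|1-\rho|\le1/L$ in $\frac34\Omega$.

Now dilate all discs about their centres at the rate $e^\tau$, and merge them whenever they touch. This gives families $\cB(\tau)$ of disjoint closed discs of total radius $e^\tau\e L^7$. We stop at $\Lambda=L-27\log L$, when the total radius is $\ell_1$. Since $B\subset B'$ implies $\lambda B\subset\lambda B'$ for $\lambda\ge1$, we have:
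\begin{equation}\label{nest}
\text{if $B\in\cB(\tau)$ and $\tau'\ge\tau$, then $e^{\tau'-\tau}B$ lies in a disc of $\cB(\tau')$.}
\end{equation}

Call {\it final} the discs of $\cB(\Lambda)$ that meet $\supp\chi$. They lie in $\frac34\Omega$. For a disc $B$ of the process contained in a final disc, let $d_B$ be the degree of $\psi$ on $\pa B$. If $B$ has radius $r$, then $\frac12\int_{\pa B}|\nabla\psi|^2\ge(1-\frac1L)\pi d_B^2/r$. We integrate this over the disjoint annuli swept out by the process. Using \eqref{smallA} and $\frac12|\nabla\psi|^2\le(1+\frac1L)\fe_0+L|\mathsf A|^2\rho$, we get for $B\in\cB(\tau)$
\begin{equation}\label{ball}
\int_B\fe_0\ge\Big(1-\frac CL\Big)I_B\quad\text{whenever}\quad I_B:=\pi\int_0^\tau\sum_{B'\in\cB(s),\,B'\subset B}d_{B'}^2\,ds\ge1 .
\end{equation}

\smallskip
\noindent{\it Step 2: one final disc.}
Let $B^*$ be a final disc of degree $d$, and set
\[
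E^*=\int_{B^*}\tilde\fe,\qquad \Delta=E^*-\pi Ld+C'\frac{\log L}LE^*,
\]
where $C'$ is a large constant. We shall choose cores in $B^*$ such that
\begin{equation}\label{one}
\int_{B^*}(\tilde\fe-\fe_0)+\int_{B^*\setminus\cC}\tilde\fe\le C\Delta .
\end{equation}
Let $\tau_1=\frac9{10}L$. Call {\it seeds} the discs of $\cB(\tau_1)$ in $B^*$ with nonzero degree. If there is no seed, then $d=0$ and \eqref{one} holds without cores. Otherwise let $p$ be the sum of the positive degrees of the seeds and $-q$ the sum of the negative ones, so that $d=p-q$. Below, sums over $\cB(\tau)$ are restricted to $B^*$.

For $\tau\le\tau_1$ we have $\sum_{\cB(\tau)}|d_B|\ge p+q$. Thus \eqref{ball} gives $p+q\le CE^*/L$. Since $\sum_{\cB(\tau)}d_B=d$ for all $\tau$, it also gives, for $C'$ large,
\begin{equation}\label{gain}
\int_{B^*}(\tilde\fe-\fe_0)+\pi\int_0^\Lambda\sum_{\cB(\tau)}(d_B^2-d_B)\,d\tau+(p+q)\log L\le\Delta .
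\end{equation}
For $\tau\le\tau_1$ the sum in \eqref{gain} is at least $2q$. Hence $qL\le C\Delta$.

A seed $\Sigma$ of degree one is {\it isolated at time $\tau\ge\tau_1$} if the disc of $\cB(\tau)$ containing it contains no other seed. Let $\tau_\Sigma\in[\tau_1,\Lambda]$ be the supremum of these times. Consider a disc $B\in\cB(\tau)$ that does not contain an isolated seed of degree one, and define $p_B,q_B$ from the seeds in $B$. Then
\[
p_B\le d_B^2-d_B+2q_B .
\]
Indeed, if $q_B=0$, then $p_B=d_B\ne1$. If $q_B\ge1$, then $p_B=d_B+q_B$ and $d_B\le d_B^2-d_B+1$. We sum over these discs and integrate over $[\tau_1,\Lambda]$. With $p_1$ the number of seeds of degree one, \eqref{gain} and $qL\le C\Delta$ yield
\[
(p-p_1)(\Lambda-\tau_1)+\sum_\Sigma(\Lambda-\tau_\Sigma)\le C\Delta .
\]
Call $\Sigma$ {\it long} if $\tau_\Sigma\ge\tau_1+5$, and let $p_2$ be the number of long seeds. Since $\Lambda-\tau_1-5\ge L/20$, the last estimate and \eqref{gain} imply
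\begin{equation}\label{long}
(p-p_2)L+\sum_{\Sigma\text{ long}}(L-\tau_\Sigma)+p_2\le C\Delta .
\end{equation}

For a long seed, let $B_\Sigma\in\cB(\tau_\Sigma-5)$ and $\hat B_\Sigma\in\cB(\tau_\Sigma-1)$ be the discs that contain it. By \eqref{nest}, $40B_\Sigma\subset\hat B_\Sigma$. Two discs of the process are disjoint or nested, and each $\hat B_\Sigma$ contains only one seed, so the $\hat B_\Sigma$ are disjoint. As $B_\Sigma$ has degree one, \eqref{ball} gives
\[
\int_{B_\Sigma}\tilde\fe\ge\iota_\Sigma:=\pi\tau_\Sigma-C\ge\tfrac45\pi L .
\]
By \eqref{long} and $d\le p$, we have $E^*-\sum_{\text{long}}\iota_\Sigma\le C\Delta$. This quantity bounds the energy in $B^*$ outside the discs $B_\Sigma$. It also bounds the sum of the nonnegative numbers $\int_{\hat B_\Sigma}\tilde\fe-\iota_\Sigma$. If $\int_{\hat B_\Sigma}\tilde\fe>\frac75\pi L$, the corresponding number is at least $\frac27\int_{\hat B_\Sigma}\tilde\fe$, so these discs carry a total energy of at most $C\Delta$. We take as cores the remaining $B_\Sigma$. Then \eqref{core} and \eqref{one} hold.

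\smallskip
\noindent{\it Step 3: summation.}
Let $\kappa$ be a smooth function on $[0,\infty)$ with $\kappa(\rho)=1/\rho$ for $\rho\ge\frac12$. Put $j=\im(\bar\psi\nabla\psi)$ and $j'=\kappa(\rho)j$. Then $|j-j'|\le C|1-\rho||\nabla\psi|$, so $\|j-j'\|_{L^1}\le C\e E$. The function $\curl j'=2(\rho\kappa)'(\rho)J\psi$ is bounded by $C|\nabla\psi|^2$. It vanishes on $\supp\chi$ outside the final discs, and its integral over $B^*$ is $2\pi d_{B^*}$. If $x_{B^*}$ denotes the centre of $B^*$, it follows that
\[
\Big|\int\chi J\psi-\pi\sum_{B^*}\chi(x_{B^*})d_{B^*}\Big|\le C\frac{\e+\ell_1}{\ell_0}E\le CL^{-15}E .
\]
Multiply \eqref{one} by $\chi(x_{B^*})$, sum over the final discs, and add the integrals over their complement. Since $\chi$ varies by at most $CL^{-15}$ on each final disc, we obtain \eqref{loc}.
\end{proof}

\subsection{The excess current}

We now apply Lemma \ref{lem:core} on spacelike planes. Fix a space-time point $z$ and freeze the velocity there:
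\[
P_z^\mu=-\cT^{\mu\nu}U_\nu(z),\qquad X_z=U^\mu(z)D_\mu u .
\]
Within distance $C\ell_0$ of $z$ we have $|P_z-P|\le C\ell_0\fe$ and $|X_z-X|^2\le C\ell_0^2\fe$. These errors will be absorbed by the term with $L^{-1}\log L$ in \eqref{loc}.

Let $n$ be a future-directed unit timelike vector with $n^0\le\max\{2,\sup\gamma\}$. Choose proper Lorentz coordinates $(s,y)$ with $\pa_s=n$, and write $U(z)=\gamma'(1,\beta')$ in these coordinates. Completing the square gives
\begin{equation}\label{frame}
-n_\mu P_z^\mu=\frac{|X_z|^2}{2\gamma'}+\frac12G^{ab}S_{ab}+\gamma'W,\qquad G=\gamma'(I-\beta'\otimes\beta'),\qquad -n_\mu V^\mu=J_yu,
\end{equation}
where $a,b\in\{1,2\}$. The matrices $G^{\pm1}$ are bounded, and $\det G=1$. The substitution $y=G^{1/2}\tilde y$ thus preserves areas and the Jacobian, and it turns $\frac12G^{ab}S_{ab}$ into a density of the form $\fe_0$. So Lemma \ref{lem:core} applies on each plane $\{s=\mathrm{const}\}$, with $\tilde\fe=-n_\mu P^\mu_z$, provided that its hypothesis $E\le L^4$ holds.

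Fix smooth functions $\chi^0$ on $\R$ and $\chi^1$ on $\R^2$, with values in $[0,1]$, integral $1$ and support in the unit ball. For $y\in\R^2$ let $\chi^1_y(x)=\chi^1((x-y)/\ell_0)$. With a large constant $C_1$, define the local excess at time $t$ by
\[
Z(t,y)=\int\chi^1_y\cZ^0\,dx+C_1\frac{\log L}L\int\chi^1_y\fe\,dx+C_1L^{-10}\int_{B(y,C_1\ell_0)}e_*\,dx .
\]

\begin{lemma}[Coercivity]\label{lem:coer}
For $t\le T_*$ we have $Z(t,y)\ge0$ and $\ell_0^{-2}\int_{|y|\le R}Z(t,y)\,dy\le C\cD(t)$. Moreover \eqref{coer} holds.
\end{lemma}

\begin{proof}
Use \eqref{frame} with $n=\pa_0$ and $z=(ct,y)$. The bound $E\le L^4$ follows from \eqref{crude}. The integral of $L^{10}$ over the cores is at most $\pi L^{-30}$, and $E\ge L$ if there is a core. Hence \eqref{loc} gives
\begin{equation}\label{Zloc}
\int\chi^1_y\big(|X|^2+W+\min\{\fe,L^{10}\}\big)\,dx\le CZ(t,y).
\end{equation}

Let $\zeta(y)$ equal $1$ for $|y|\le R$, $\log(R^2/|y|)/\log R$ for $R\le|y|\le R^2$, and $0$ beyond. Put $\phi=\ell_0^{-2}\int\zeta(y)\chi^1_y\,dy$. Then $0\le\phi\le1$, $\phi=1$ on $\supp\omega$, $|\nabla\phi|\le1$ and $\|\nabla\phi\|_{L^2}\le CL^{-5/2}$. Since $j=Nv+N(\rho-1)v+\im(\bar uDu)$ and $|u|\le1+|\rho-1|$,
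\[
\int\phi\,Ju=-\frac12\int\nabla^\perp\phi\cdot j=\frac N2\int\phi\,\omega+O(L^{-1})=\pi N+O(L^{-1}).
\]
Together with \eqref{crude}, this yields
\[
\ell_0^{-2}\int\zeta Z\,dy+\int(1-\phi)\fe\,dx\le\cE-\pi NL+C\frac{\log L}L\cE+C .
\]
The left side is nonnegative, so $\cE\ge\pi NL-CN\log L$. The right side is at most $C\cD$, because $\cE\le\pi NL+\cD$. Integrating \eqref{Zloc} against $\ell_0^{-2}\zeta$ completes the proof.
\end{proof}

For a space-time point $z=(z^0,z')$ and a large constant $C_0$, let
\[
\chi_z=\chi^0\Big(\frac{x^0-z^0}{\ell_0}\Big)\chi^1_{z'}(x),\qquad Q_z=\{|x^0-z^0|\le C_0\ell_0,\ |x-z'|\le C_0\ell_0\}.
\]
We only consider points with $Q_z\subset[0,cT_*]\times\R^2$. Double integrals are taken with respect to $dx^0dx$, which is Lorentz invariant. With one more large constant $C_2$, put
\[
\cR(z)=\frac{\log L}L\iint\chi_z\fe+L^{-10}\iint_{Q_z}e_*,\qquad M(z)=\iint\chi_z\cZ^0+C_2\cR(z).
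\]

\begin{lemma}[Control of the excess current]\label{lem:causal}
We have $\cR(z)\le M(z)$ and $\big|\iint\chi_z\cZ^\mu\big|\le4M(z)$ for $\mu=0,1,2$.
\end{lemma}

\begin{proof}
Take coordinates $(s,y)$ as in \eqref{frame}. The support of $\chi_z$ lies in a cylinder of size $C\ell_0$. For $C_0$ large, $Q_z$ contains a neighbourhood of width $2\ell_0$ of all the discs $\Omega$ needed on the planes that meet this support.

The energy densities of the two frames are comparable. By the local energy inequality for \eqref{GL}, the energy in $\Omega$ at time $s$ is at most the energy in the $\ell_0$-neighbourhood of $\Omega$ at any time $s'$ with $|s-s'|\le\ell_0$. Averaging over $s'$ and using \eqref{crude}, we bound it by $C\ell_0^{-1}\iint_{Q_z}e\le CL^3$. Since $\fe\le C(e+L^2\rho)$, we get on each of these planes
\begin{equation}\label{slice}
E(s):=\int_\Omega e_*\,dy\le CL^3 .
\end{equation}
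So Lemma \ref{lem:core} applies. Integrating \eqref{loc} in $s$ gives $\iint\chi_z(-n_\mu\cZ^\mu)\ge-C\cR(z)$.

If $k$ is a covector with $|k|\le\frac14$, then $dx^0+k$ is a bounded positive multiple of $-n_\mu dx^\mu$ for an admissible $n$. Therefore
\[
\iint\chi_z(\cZ^0+k_\mu\cZ^\mu)\ge-C\cR(z).
\]
We choose $C_2=C+1$, and take $k=0$ and $k=\pm\frac14dx^\mu$.
\end{proof}

\subsection{Commutator estimate}

The next lemma is the main step of the proof.

\begin{lemma}[Time-averaged stress of the cores]\label{lem:shear}
We have
\[
\Big|\iint\chi_z\,\sigma^{\mu\nu}(z)S_{\mu\nu}\Big|\le C|\sigma(z)|\,M(z).
\]
\end{lemma}

\begin{proof}
We work in the rest frame $n=U(z)$, with coordinates $(s,y)$, and write $\chi=\chi_z$. In this frame $\sigma(z)$ is a symmetric trace-free $2\times2$ matrix $\sigma$, which we normalize by $|\sigma|=1$. Also $G=I$ and $\tilde\fe=\frac12|X_z|^2+\frac12|D_yu|^2+W$. In this proof $e$ denotes the unmodulated energy density of the rest frame. It satisfies
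\begin{equation}\label{cons}
\pa_se+\dv p=0,\qquad \pa_sp+\dv\Pi=0,
\end{equation}
where
\[
p=-\re(\pa_s\bar u\nabla u),\qquad \Pi=\re(\nabla\bar u\otimes\nabla u)-\big(\tfrac12|\nabla u|^2-\tfrac12|\pa_su|^2+W\big)I .
\]
Note that $|p|\le e$, $|p|\le|\pa_su|\sqrt{2e}$ and $|\Pi|\le Ce$.

On each plane $\{s=\mathrm{const}\}$ let $\cC$ be the union of the cores given by Lemma \ref{lem:core}. Let $\Gamma(s)$ be the right side of \eqref{loc}, with $E$ replaced by the larger quantity $CE(s)$, where $E(s)$ is defined in \eqref{slice}. After enlarging the constants in $\Gamma$, we have
\begin{equation}\label{Gamma}
\int\chi|X_z|^2\,dy+\int_{\Omega\setminus\cC}\chi\tilde\fe\,dy+L^{-10}E(s)\le C\Gamma(s),\qquad \int\Gamma(s)\,ds\le CM(z).
\end{equation}
The second bound follows from Lemma \ref{lem:causal}.

\smallskip
\noindent{\it Step 1: the radius.}
Near $\supp\chi$ define
\[
r(s,y)=\sup\Big\{r\le\ell_1:\ \int_{B(y,r)}e(s)\le\tfrac32\pi L\Big\},\qquad \bar m(s,y)=\frac1L\int_{B(y,r(s,y))}e(s)\le\tfrac32\pi .
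\]
The function $r$ is positive because $u$ is smooth. By \eqref{cons} and $|p|\le e$, the energy in $B(y',r-|y-y'|-|s-s'|)$ at time $s'$ is at most the energy in $B(y,r)$ at time $s$. Hence $r$ is $1$-Lipschitz in $y$ and in $s$.

We record three facts on a fixed plane. First, by \eqref{smallA} and Fubini's theorem,
\begin{equation}\label{f1}
\int\chi\,\bar m\,|A|^2\rho\,dy\le CL^{-38}E(s).
\end{equation}

Second, let $\mathcal N=\{(y,y'):|y-y'|\le r(y)/2\}$. On $\mathcal N$ we have $|y-y'|\le r(y')$ and $|\chi(y)-\chi(y')|\le CL^{-15}$. So for every $F\ge0$,
\begin{equation}\label{f2}
\frac1L\iint_{\mathcal N}\chi(y)\big(F(y)e(y')+e(y)F(y')\big)\,dy\,dy'\le2\int\chi F\bar m\,dy+CL^{-15}\int_\Omega F\,dy .
\end{equation}

Third, by \eqref{smallA} and \eqref{slice}, the integrals of $e$ and $\tilde\fe$ over a disc of radius at most $\ell_1$ differ by at most $1$. If $y$ lies in a core $B$, then \eqref{core} shows that $r(y)$ is at least $39$ times the radius of $B$. Thus $B\subset B(y,r(y)/16)$, and
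\begin{equation}\label{f3}
\int_{B(y,r(y)/16)}e>\tfrac34\pi L\qquad\text{for }y\in\cC .
\end{equation}
It follows that
\begin{equation}\label{f4}
\text{no two points $y,y'\in\cC$ satisfy } r(y)/4\le|y-y'|\le r(y)/2 .
\end{equation}
Otherwise $r(y')\le\frac32r(y)$, and the discs in \eqref{f3} for $y$ and $y'$ would be disjoint subsets of $B(y,r(y))$. Their total energy would exceed $\frac32\pi L$, contrary to the definition of $r$.

\smallskip
\noindent{\it Step 2: the test field.}
Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. With $k=\eta(|y-y'|/r(s,y))$, set
\[
m=\frac1{\pi L}\int k\,e(s,y')\,dy',\qquad q=\frac1{\pi L}\int(y-y')\,k\,e(s,y')\,dy',\qquad \xi=\frac{q}{\max\{m,\frac12\}} .
\]
The field $\xi$ is Lipschitz, and $|q|\le rm$, $|\xi|\le\ell_1$. The first derivatives of $k$ are $O(1/r)$, and they are supported where $r/4\le|y-y'|\le r/2$. Let $\alpha(s,y)$ be $L^{-1}$ times the integral of $e$ over this annulus. Using the first equation of \eqref{cons} for the time derivatives, we find
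\[
|\nabla m|+|\pa_sm|\le\frac{C\alpha}r,\qquad \nabla q=mI+O(\alpha),\qquad \pa_sq=-\frac1{\pi L}\int k\,p\,dy'+O(\alpha).
\]
Consequently, with $\theta=\min\{2m,1\}$,
\begin{equation}\label{dxi}
\nabla\xi=\theta I+O(\alpha),\qquad |\pa_s\xi|\le C\alpha+\frac CL\int_{B(y,r/2)}|p|\,dy' .
\end{equation}
We have $\theta\le\bar m$, and $\theta=1$ on $\cC$ by \eqref{f3}.

\smallskip
\noindent{\it Step 3: the momentum equation.}
Test the second equation of \eqref{cons} with $\chi\sigma\xi$. The terms in which a derivative falls on $\chi$ contain the factor $\ell_1/\ell_0=L^{-15}$. Hence
\begin{equation}\label{Hint}
\Big|\int H(s)\,ds\Big|\le C\cR(z),\qquad H(s):=\int\chi\big(p\cdot\sigma\pa_s\xi+\Pi:\nabla(\sigma\xi)\big)\,dy .
\end{equation}
By \eqref{dxi},
\begin{equation}\label{Herr}
\Big|H(s)-\int\chi\theta\,\sigma:\Pi\,dy\Big|\le C\int\chi e\alpha\,dy+\frac CL\iint_{\mathcal N}\chi(y)|p(y)||p(y')|\,dy\,dy' .
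\end{equation}
For the first term on the right we use \eqref{f4}, and then \eqref{f2} with $F=e\mathbf 1_{\Omega\setminus\cC}$. For the second we use
\[
|p(y)||p(y')|\le|\pa_su(y)|^2e(y')+e(y)|\pa_su(y')|^2
\]
and \eqref{f2} with $F=|\pa_su|^2$. The right side of \eqref{Herr} is therefore at most
\[
C\int\chi\,\bar m\,\big(e\mathbf 1_{\Omega\setminus\cC}+|\pa_su|^2\big)\,dy+CL^{-15}E(s).
\]
Since $e\le2\tilde\fe+C|A|^2\rho$ and $|\pa_su|^2\le2|X_z|^2+C|A|^2\rho$, this is at most $C\Gamma(s)$ by \eqref{f1} and \eqref{Gamma}.

It remains to compare $\theta\,\sigma:\Pi$ with $\sigma:S$. As $\sigma$ is trace-free,
\[
|\sigma:S-\theta\,\sigma:\Pi|\le C(1-\theta)\tilde\fe+C\bar m\big(|A|\sqrt{\rho e}+|A|^2\rho\big).
\]
The first term vanishes on $\cC$. By \eqref{f1} and the Cauchy--Schwarz inequality, the integral of the second against $\chi$ is at most $CL^{-19}E(s)$. We conclude that
\[
\Big|\int\chi\,\sigma:S\,dy-H(s)\Big|\le C\Gamma(s).
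\]
Now integrate in $s$, and use \eqref{Gamma}, \eqref{Hint} and $\cR\le M$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Estimate \eqref{coer} is part of Lemma \ref{lem:coer}. To prove \eqref{growth}, we integrate \eqref{id} over $[0,ct]\times\R^2$ and treat the terms in turn.

Let $\mathcal Q$ be the set of $z$ with $C_0\ell_0\le z^0\le ct-C_0\ell_0$ and $|z'|\le R$, and put $\Phi=\ell_0^{-3}\int_{\mathcal Q}\chi_z\,dz$. Then $0\le\Phi\le1$. Moreover $\Phi=1$ except in two time layers of thickness $C\ell_0$ and in the region $|x|\ge R-1$. By \eqref{coef},
\[
|\sigma^{\mu\nu}S_{\mu\nu}|+|f_\mu\cZ^\mu|\le\frac{CLe_*}{c(1+|x|)} .
\]
By \eqref{crude} and $\cE\le L^3$, the integral of this bound against $1-\Phi$ is at most $C(\ell_0+R^{-1})L^4\le C$.

On the support of $\chi_z$ we replace $\sigma$ and $f$ by their values at $z$. This changes the integrand by at most $Cc^{-1}\ell_0\big(\fe+Le_*/(1+|x|)\big)$, for a total cost of $C\ell_0L^4\le C$. Lemmas \ref{lem:causal} and \ref{lem:shear} now give
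\[
\Big|\int_0^{ct}\!\!\int\big(\sigma^{\mu\nu}S_{\mu\nu}+f_\mu\cZ^\mu\big)\Big|\le\frac Cc\,\ell_0^{-3}\int_{\mathcal Q}M(z)\,dz+C\le C\int_0^t\cD\,dt'+C .
\]
In the last step we used $\int\chi^1_y\cZ^0\,dx\le Z(t',y)$ and Lemma \ref{lem:coer} for the main part of $M$, and \eqref{crude} for $\cR$.

The next three terms are estimated at fixed time, using \eqref{coef} and \eqref{coer}. First,
\[
c\int|\vartheta|\,(|X|^2+2W)\,dx\le C\cD .
\]
Second, $a-f$ is orthogonal to $U$, so $(a-f)^\mu P_\mu=-\re\big(\bar X(a-f)^\mu D_\mu u\big)$. Since $c^{-2}\cE\le\pi N^2+K\cD$,
\[
c\int|(a-f)_\mu P^\mu|\,dx\le\frac{C\delta}c\sqrt{\cE\cD}\le C\cD+CN^2\delta^2 .
\]
Third, $|u|\le1+|\rho-1|$ gives
\[
N\int|h_1||u||X|\,dx\le CN\delta\sqrt{\cD}\le C\cD+CN^2\delta^2 .
\]

Finally, we write $Y^\mu\pa_\mu\rho=\pa_\mu\big((\rho-1)Y^\mu\big)-(\rho-1)\pa_\mu Y^\mu$. The space-time integral of this term is at most $C(1+c)\e L^{7/2}\le C$. Adding these bounds proves \eqref{growth}. \qed

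\section{Proof of Theorem \ref{thm}}\label{sec:proof}

\subsection{Euler--Poisson and Euler--Maxwell cases}

In both regimes we can enlarge $K$ so that $N\le KL$ and $|w|\le(1-K^{-1})c$ for small $\e$. In case (i),
\[
h_1=-c^{-1}\pa_tb,\qquad h_2=(\pa_t+w\cdot\nabla)\big((\gamma-1)w\big)+2c^{-2}bw^\perp .
\]
In case (ii),
\[
h_1=c\,(c_*^{-2}-c^{-2})\pa_tb,\qquad h_2=(\pa_t+w\cdot\nabla)\big((\gamma-\gamma_*)w\big)+2(c^{-2}-c_*^{-2})bw^\perp .
\]
In either case \eqref{H} gives $\delta\le C\delta_\e\le1$, so Section \ref{sec:mod} applies.

We have $\cE(0)\le CL^2$, and $\cE$ is continuous. Let $T_*\le T$ be the largest time such that $\cE\le L^3$ on $[0,T_*]$. By \eqref{defD}, \eqref{growth} and Gr\"onwall's lemma,
\begin{equation}\label{gron}
\cD(t)\le C\big((\cE(0)-\pi NL)_++N\log L+N^2\delta_\e^2\big)\qquad\text{for }t\le T_* .
\end{equation}
In particular $\cE\le CL^2$ on $[0,T_*]$, which forces $T_*=T$.

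It remains to bound the left side of \eqref{main} by $C\sup_t\cD/N^2$. For the first two terms this is \eqref{coer}, since $X=\gamma c^{-1}(D_tu+w\cdot Du)$ and $c^2/(NL)=N^{-2}$. For the other two, note that
\[
|j-Nv|+c^{-1}|j_0-Nb|\le C(1+|\rho-1|)\sqrt\fe+CL|\rho-1| .
\]
The terms containing $\rho-1$ have integral at most $C\e L^3$ over a unit disc $B$. By \eqref{coer},
\[
\int_B\sqrt\fe\,dx\le\Big(\pi\int\min\{\fe,L^{10}\}\,dx\Big)^{1/2}+L^{-5}\cE\le C\sqrt\cD .
\]
Together with \eqref{gron}, this proves \eqref{main}. The convergence of the vorticity follows from $2Ju=\curl j$. \qed

\subsection{Well-prepared data}

\begin{lemma}\label{lem:data}
In the setting of Theorem \ref{thm}, suppose that $\omega(0)\ge0$. Then for small $\e$ there are smooth data $(u(0),\pa_tu(0))$ with $\cE(0)\le\pi NL+CN\log L$.
\end{lemma}

\begin{proof}
All fields are taken at $t=0$. Let $\mathsf k(x)=x^\perp/|x|^2$ and $v'=\mathsf k*\omega/(2\pi)$. Then $v-v'$ is curl-free, so $v=v'+\nabla\varphi$ for a smooth $\varphi$. Put $\lambda=L^{-10}$ and $\mathsf k_\lambda=\mathsf k\mathbf 1_{|x|\ge\lambda}$. Choose $x_1,\dots,x_N$ independently with law $\omega/(2\pi)$, and set
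\[
\Theta=\sum_{n=1}^N\mathsf k_\lambda(\cdot-x_n)-Nv' .
\]
The mean of $\Theta$ is $O(N\lambda)$ and has bounded support. The variance of $\mathsf k_\lambda(x-x_1)$ is $O(|x|^{-4})$ at infinity, and its integral in $x$ is at most $C\log(1/\lambda)$. Hence $\mathbb E\|\Theta\|_{L^2}^2\le CN\log L$. The probability that two of the points are within distance $L^{-2}$ is at most $CN^2L^{-4}$, which tends to zero. We can therefore fix points that are $L^{-2}$-separated and satisfy $\|\Theta\|_{L^2}^2\le CN\log L$.

Let $G=\gamma(I-c^{-2}w\otimes w)$ and $M_n=G(x_n)^{-1/2}$, so that $\det M_n=1$. Let $F:[0,\infty)\to[0,1]$ be smooth, with $F(r)=r$ near $0$ and $F(r)=1$ for $r\ge1$. We identify $\R^2$ with $\mathbb C$ and define
\[
\Psi_n(x)=F\Big(\frac{|M_nx|}\e\Big)\frac{M_nx}{|M_nx|}\quad\text{for }|x|\le\frac\lambda2,\qquad \Psi_n(x)=\frac x{|x|}\quad\text{for }|x|\ge\lambda .
\]
The angle between $x$ and $M_nx$ is less than $\pi/2$. So we can interpolate the phase smoothly in the remaining annulus, with $|\Psi_n|=1$ and $|\nabla\Psi_n|\le C/\lambda$. Take
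\[
u=e^{iN\varphi}\prod_{n=1}^N\Psi_n(\cdot-x_n),\qquad \pa_tu=iNbu-w\cdot Du .
\]
The first term of $\fe$ then vanishes. Outside the discs $B(x_n,\lambda)$ we have $\fe\le C|\Theta|^2$. In $B(x_n,\lambda)$, the vector $Du$ equals $\nabla\Psi_n+i\Theta\Psi_n$ up to a factor of modulus one, and $|\Theta|\le CL^3$. Replacing $G$ by $G(x_n)$ and dropping $\Theta$ changes the energy of this disc by $O(1)$. After the area-preserving substitution $y=M_n(x-x_n)$, what remains is the energy of a radial vortex, which is at most $\pi L+C$. Summing over $n$ gives the claim.
\end{proof}

\end{document}
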